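\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}

\title{A power saving for isosceles-free subsets of the grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ and $B$ be subsets of the $n\times n$ grid with $|A|^2|B|\ge n^{23/4+\eps}$. We prove that, up to a factor $n^{\eps}$, the points of $B$ have at least as many incidences with the perpendicular bisectors of $A$ as they would if both sets were random. No regularity is assumed.

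In particular, a subset of the grid with no isosceles triangle has at most $n^{23/12+o(1)}$ points. This gives a power saving in a problem attributed to Erd\H{o}s, for which the previous bound was $n^2\exp(-c\log n/\log\log n)$. The proof is an arithmetic version of the method for incidence lower bounds of Cohen, Pohoata, and Zakharov.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Three non-collinear points $p,a,a'\in\R^2$ form an \emph{isosceles triangle} with \emph{apex} $p$ if $|p-a|=|p-a'|$. Such a triangle is an incidence between the point $p$ and the perpendicular bisector of $a$ and $a'$. Upper bounds for these incidences are a standard tool in the study of distinct distances, see \cite{PT}. We are interested in the opposite direction: how large does a set of lattice points have to be before such an incidence is forced?

Write $[n]=\{1,\dots,n\}$, and let $r(n)$ be the largest size of a subset of $[n]^2$ with no isosceles triangle. Some authors also forbid three equally spaced collinear points. That can only decrease $r(n)$, so our bounds hold under both conventions.

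\begin{theorem}\label{thm:main}
For every $\eps>0$ we have $r(n)\lesssim_\eps n^{23/12+\eps}$.
\end{theorem}

The proof counts the triangles, and it allows the apex to come from a second set.

\begin{theorem}\label{thm:two}
Let $\eps>0$ and $n>n_0(\eps)$. If $A,B\subset[n]^2$ satisfy $|A|^2|B|\ge n^{23/4+\eps}$, then there are at least
\[
n^{-2-\eps}|A|^2|B|
\]
isosceles triangles with apex in $B$ and the other two vertices in $A$.
\end{theorem}

By the divisor bound the whole grid spans at most $n^{4+o(1)}$ isosceles triangles. Random sets therefore show that the count in Theorem~\ref{thm:two} is optimal up to the factor $n^{\eps+o(1)}$. We do not expect the exponent $23/12$ to be optimal. Theorem~\ref{thm:main} settles whether $r(n)\le n^{2-c}$ for some $c>0$, but the true order of $r(n)$ remains open.

\subsection{Background on isosceles triangles in the grid}
Solymosi \cite{Sol} attributes the problem of estimating $r(n)$ to Erd\H{o}s. It was raised again by Wu \cite{Wu}, and Charton, Ellenberg, Wagner, and Williamson \cite{CEWW} used it as a test case for machine search. Their experiments suggest that the growth is close to linear.

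The upper bounds have been very far from this. If $A$ has no isosceles triangle, then a circle centered at a point of $A$ contains at most two points of $A$. The Landau--Ramanujan theorem on sums of two squares then gives $r(n)\lesssim n^2/\sqrt{\log n}$. To our knowledge the best previous bound is
\begin{equation}\label{eq:previous}
r(n)\le n^2\exp\Bigl(-c\,\frac{\log n}{\log\log n}\Bigr),
\end{equation}
proved by Croot, Mao, Pohoata, Sheffer, and Yip \cite{CMPSY} with a combinatorial large sieve. Apart from the value of $c$, this is the limit of any argument that looks at a single apex. Indeed, a circle about a grid point contains at most $\exp(C\log n/\log\log n)$ grid points, so there are sets of size $n^2\exp(-C\log n/\log\log n)$ whose distances to a given point are all different.

Lee, Pohoata, and Zhu \cite{LPZ} recently showed that a power saving holds if the square grid is replaced by a suitably constructed Minkowski grid. For some $\delta>0$ they find $N$ points in the plane such that every subset of size $\gtrsim N^{1-\delta}$ contains an isosceles triangle.

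\subsection{Applications}
Theorem~\ref{thm:main} shows that the ordinary grid has the same property, with any $\delta<1/24$. We record this along with two other consequences.

\begin{cor}
Let $\eps>0$.
\begin{enumerate}
\item For every $N$ there are $N$ points in the plane such that each subset with no isosceles triangle has size $\lesssim_\eps N^{23/24+\eps}$.
\item A coloring of $[n]^2$ with no monochromatic isosceles triangle uses $\gtrsim_\eps n^{1/12-\eps}$ colors.
\item If $n>n_0(\eps)$ and $A\subset[n]^2$ has $|A|\ge n^{15/8+\eps}$, then all but $n^{2-\eps}$ points of $[n]^2$ are equidistant from two distinct points of $A$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take any $N$ points of $[n]^2$ with $n=\lceil\sqrt N\rceil$. For (2), apply Theorem~\ref{thm:main} to the largest color class. For (3), let $B$ be the set of exceptional points. Theorem~\ref{thm:two} forces $|A|^2|B|<n^{23/4+\eps}$.
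\end{proof}

\subsection{A weighted count and the main incidence lower bound}\label{sec:count}
If we count all triples $(p,a,a')\in A^3$ with $|p-a|=|p-a'|$, the trivial ones with $a=a'$ are in the majority as soon as $A$ is polynomially sparse. We will use only those bisectors whose direction is an integer vector of length about
\[
M=\sqrt n .
\]
Each of these lines passes through about $M$ grid points, and for this family the trivial triples are rare.

Identify $\Z^2$ with $\Z[i]$. Let $s,t,v_1,v_2$ be independent random integers, each equal to $j$ with probability proportional to $e^{-\pi j^2/n}$. Put $u=s+it$ and $v=v_1+iv_2$. For $f_0,f_1,f_2\in\ell^2(\Z^2)$ define
\begin{equation}\label{eq:defI}
I(f_0,f_1,f_2)=\sum_{p\in\Z^2}\E\, f_0(p)\,f_1(p+uv)\,f_2(p+\bar uv).
\end{equation}
In terms of $x=p+sv$, the last two points are $x\pm itv$. Their bisector is the line $x+\R v$, which passes through $p$. The three points form an isosceles triangle with apex $p$ unless one of $s,t,v$ vanishes.

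\begin{theorem}\label{thm:incidence}
There is an absolute constant $c>0$ such that the following holds for every $\eps>0$ and $n>n_0(\eps)$. If $A,B\subset[n]^2$ and $|A|\ge n^{3/2}$, then
\[
I(1_B,1_A,1_A)\ge c\,\frac{|A|^2|B|}{n^4\log n}-n^{-9/8+\eps}|A|\,|B|^{1/2}.
\]
\end{theorem}

For random sets the left side has order $|A|^2|B|/n^4$.

\subsection{Finite fields}
Over $\F_q$ a lower bound comes for free. Fix $p$ and sort the points $a\in A\subset\F_q^2$ by the value of $(a-p)\cdot(a-p)$. By Cauchy--Schwarz at least $|A|^2/q$ pairs share a value, and this beats the $|A|$ trivial pairs once $|A|>q$. The difficulty there lies in the upper bounds, see \cite{HLR}.

In $[n]^2$ the squared distance takes nearly $n^2$ values, and the same computation gives nothing. It does remain useful modulo a small integer, and a version of it that treats all small moduli together is the starting point of our proof.

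\subsection{Prior work}
Our strategy comes from the paper \cite{CPZ} of Cohen, Pohoata, and Zakharov on incidences between points and tubes. They first prove an \emph{initial estimate} at a coarse scale, using the fact that each tube passes through a point of the configuration. They then pass to the fine scale by an \emph{inductive step} based on the high-low inequality. The two-step scheme goes back to Roth's work on Heilbronn's triangle problem \cite{Roth}, and the high-low method in its present form to Guth, Solomon, and Wang \cite{GSW}.

The main obstacle in \cite{CPZ} is concentration in sub-rectangles, and it is overcome by rescaling a well-chosen rectangle. A set of lattice points can also concentrate in residue classes, to many moduli at once. We do not select one class. Instead we prove an initial estimate in which each kind of concentration makes a nonnegative contribution.

The decomposition into major and minor arcs is taken from the circle method, in the form used for discrete averages by Bourgain \cite{Bou}. Congruences between distances modulo many primes also drive the proof of \eqref{eq:previous}. Parametrizing a quadratic equation by factorizations in order to find solutions in a dense set is a familiar idea, see for example Frantzikinakis and Host \cite{FH}.

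Besides the divisor bound and Mertens' estimate, the only outside result we need is the Szemer\'edi--Trotter theorem \cite{ST}: for $k\ge2$, the number of lines containing at least $k$ points of a finite set $A\subset\R^2$ is
\begin{equation}\label{eq:ST}
\lesssim |A|^2/k^3+|A|/k.
\end{equation}

\subsection{Paper outline}
Section~\ref{sec:sketch} describes the argument informally. Section~\ref{sec:freq} introduces the height of a frequency and bounds the multiplier of $I$. Section~\ref{sec:two} contains the initial estimate and the inductive step, and Section~\ref{sec:proofs} deduces the theorems. Two routine lemmas are proved in Appendix~\ref{sec:app}.

\subsection{Notation}
We write $U\lesssim V$ if $U\le CV$ for an absolute constant $C$, with subscripts indicating other dependencies. We write $U\lessapprox V$ if $U\lesssim_\eps n^\eps V$ for every $\eps>0$. Throughout, $n$ is large.

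The symbol $x\cdot y$ is the real dot product, while $xy$ is the product of complex numbers. Let $e(\theta)=e^{2\pi i\theta}$ and $\hat f(\xi)=\sum_x f(x)e(-\xi\cdot x)$ for $\xi\in\T^2=\R^2/\Z^2$. The distance to $\Z$ or to $\Z^2$ is denoted $\|\cdot\|$.

\section{Proof sketch}\label{sec:sketch}

\subsection{Setup}
Take $A=B$ of density $\alpha=|A|/n^2$, and let $f=1_A$. The degenerate triples contribute $O(\alpha n^2/M)$ to $I(f,f,f)$, and we would like to show that the total is at least about $\alpha^3n^2$.

In the continuous setting one moves to a coarser scale by discarding large frequencies. Here the frequencies to keep are those near a rational point with small denominator. We assign each frequency a \emph{height}, and split $f=f^{\lo}+f^{\hi}$ according to whether the height is at most a threshold $X$.

\subsection{The two steps}\leavevmode
\begin{itemize}
\item \textbf{Initial estimate.} If $X^2$ is somewhat smaller than $M$, then on low frequencies the variables $u,v$ behave like independent uniform residues together with independent Gaussians. In both models, the joint law of $uv$ and $\bar uv$ is a positive semidefinite kernel. This gives
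\[
I(f,f^{\lo},f^{\lo})\gtrsim\alpha^3n^2/\log n .
\]
The function $f^{\lo}$ may change sign, but the weight on the apex must be nonnegative. For this reason the first argument is $f$ itself.

\item \textbf{Inductive step.} A frequency of height above $X$ is nearly orthogonal modulo $1$ to only about a $1/X$ fraction of the directions $v$. We use this to show
\[
|I(f,f,f)-I(f,f^{\lo},f^{\lo})|\lessapprox\bigl(X^{-1/2}+X^{3/2}/M\bigr)\alpha^{3/2}n^2 .
\]
\end{itemize}
With $X$ slightly below $n^{1/4}$, the initial estimate dominates once $\alpha^{3/2}$ is a little larger than $n^{-1/8}$. This is the source of the exponent $2-\frac1{12}$.

\subsection{An example}
Let $A$ consist of the multiples of a Gaussian prime of prime norm $q$, so that $\alpha\approx1/q$. The triple in \eqref{eq:defI} lies in $A$ essentially when this prime divides both $p$ and $v$. Hence $I(f,f,f)\approx n^2/q^2$, which is $q$ times the random count. The excess is carried by frequencies of height about $q$. So the nonzero low frequencies cannot be treated as an error, and their sign matters.

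\section{The space of frequencies}\label{sec:freq}

\subsection{Heights}
Define the height of a frequency, and of a pair of frequencies, by
\[
h(\xi)=\min_{q\ge1}\max\{q,\,n\|q\xi\|\},\qquad
h(\xi_1,\xi_2)=\min_{q\ge1}\max\{q,\,n\|q\xi_1\|,\,n\|q\xi_2\|\},
\]
where $q$ runs over the integers. Let $\Maj(X)=\{\xi\in\T^2:h(\xi)\le X\}$. This set is symmetric about the origin. Multiplication by $q$ preserves the measure on $\T^2$, so
\begin{equation}\label{eq:measure}
|\Maj(X)|\lesssim X^3/n^2 .
\end{equation}

Call $q$ \emph{admissible} for $\xi$ if $\max\{q,n\|q\xi\|\}\le 2M/3$. Lift $\xi$ to $\R^2$ and let $b\in\Z^2$ be the lattice point nearest to $q\xi$. This gives a decomposition
\[
\xi=\gamma+\eta,\qquad \gamma=b/q\in\Q^2/\Z^2,\qquad q|\eta|=\|q\xi\|.
\]

\begin{lemma}\label{lem:unique}
Suppose $h(\xi)\le2M/3$. Then $\gamma$ and $\eta$ do not depend on the admissible $q$. If $q(\xi)$ denotes the order of $\gamma$, then
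\[
h(\xi)=q(\xi)\max\{1,n|\eta|\}.
\]
\end{lemma}

\begin{proof}
If $q'$ is also admissible, with corresponding $b'$ and $\eta'$, then
\[
|q'b-qb'|=qq'|\eta-\eta'|\le 2\,(2M/3)^2/n<1 .
\]
Thus $b/q=b'/q'$. Every admissible $q$ is therefore a multiple of $q(\xi)$, with $\max\{q,n\|q\xi\|\}=q\max\{1,n|\eta|\}$. The integer $q(\xi)$ is itself admissible, so it attains the minimum.
\end{proof}

In particular, for $X\le M/3$ the set $\Maj(X)$ is the disjoint union of the discs
\begin{equation}\label{eq:discs}
\Maj_\gamma=\{\gamma+\eta:|\eta|\le X/(qn)\},\qquad \gamma\text{ of order }q\le X .
\end{equation}

Now suppose $h(\xi_1,\xi_2)\le M/3$, and put $\xi_0=-\xi_1-\xi_2$. An integer attaining this height is admissible for all three frequencies. Their decompositions $\xi_j=\gamma_j+\eta_j$ thus satisfy $\sum_j\gamma_j=0$ and $\sum_j\eta_j=0$. Writing $q_j=q(\xi_j)$, we get
\begin{equation}\label{eq:joint}
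\begin{gathered}
q:=\lcm(q_1,q_2)=\lcm(q_0,q_1)=\lcm(q_0,q_2),\\
h(\xi_1,\xi_2)=q\max\{1,n|\eta_1|,n|\eta_2|\}.
\end{gathered}
\end{equation}

\subsection{The multiplier}
By Poisson summation, the normalizing constant in the law of $s$ is $\sum_je^{-\pi j^2/n}=M(1+O(e^{-n}))$. Likewise $\Delta(\theta):=\E\,e(s\theta)$ is a positive multiple of $\sum_je^{-\pi n(\theta-j)^2}$, and
\[
0\le\Delta(\theta)\le1,\qquad \Delta(\theta)\lesssim e^{-\pi n\|\theta\|^2}.
\]
Each factorization $uv=w$ has probability $\lesssim n^{-2}e^{-2\pi|w|/n}$. The divisor bound in $\Z[i]$ gives, uniformly in $w\ne0$,
\begin{equation}\label{eq:divisor}
\Pr(uv=w)\lessapprox n^{-2},\qquad \Pr(uv=0)\lesssim n^{-1}.
\end{equation}

Fourier inversion turns \eqref{eq:defI} into
\begin{equation}\label{eq:fourier}
I(f_0,f_1,f_2)=\iint \hat f_0(-\xi_1-\xi_2)\,\hat f_1(\xi_1)\,\hat f_2(\xi_2)\,m(\xi_1,\xi_2)\,d\xi_1d\xi_2,
\end{equation}
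where
\begin{align}
m(\xi_1,\xi_2)&=\E\,e(\xi_1\cdot uv+\xi_2\cdot\bar uv)\label{eq:m1}\\
&=\E_v\,\Delta\bigl((\xi_1+\xi_2)\cdot v\bigr)\,\Delta\bigl((\xi_1-\xi_2)\cdot iv\bigr).\label{eq:m2}
\end{align}
The second formula comes from averaging over $s$ and $t$, and it shows that $m\ge0$. We need a pointwise bound and an integral bound for $m$.

\begin{lemma}\label{lem:pointwise}
For all $\xi_1,\xi_2,\xi\in\T^2$,
\[
m(\xi_1,\xi_2)\lessapprox\frac1{h(\xi_1,\xi_2)}+\frac1M,\qquad
\E_v\,\Delta(\xi\cdot v)\lessapprox\frac1{h(\xi)}+\frac1M .
\]
\end{lemma}

\begin{proof}
Put $R=M\log n$, $\delta=(\log n)/M$, $\theta_1=\xi_1+\xi_2$, and $\theta_2=-i(\xi_1-\xi_2)$. Let $K$ be the number of $v\in\Z^2$ with $|v|\le R$ and $\|\theta_j\cdot v\|\le\delta$ for $j=1,2$. By \eqref{eq:m2} and Gaussian decay, $m(\xi_1,\xi_2)\lesssim K/n+n^{-10}$.

Lemma~\ref{lem:bohr} gives two possibilities. The first is $K\lesssim M\log^3n$, and then we are done. The second is that some $q\ge1$ satisfies
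\[
\max\{q,\,n\|q\theta_1\|,\,n\|q\theta_2\|\}\lesssim (n\log^2n)/K .
\]
Since $2\xi_1=\theta_1+i\theta_2$ and $2\xi_2=\theta_1-i\theta_2$, the integer $2q$ shows that $h(\xi_1,\xi_2)\lesssim(n\log^2n)/K$. This proves the first bound.

For the second, choose $\xi'$ with $2\xi'=\xi$. Then $\E_v\Delta(\xi\cdot v)=m(\xi',\xi')$ and $h(\xi)\le2h(\xi',\xi')$.
\end{proof}

\begin{lemma}\label{lem:integral}
For every integer $q\ge1$, every $0<\delta\le1/M$, and every $\xi_2\in\T^2$,
\[
\int_{\|q\xi_1\|\le\delta}m(\xi_1,\xi_2)\,d\xi_1\lessapprox n^{-2}.
\]
\end{lemma}

\begin{proof}
The nonnegative function
\[
\psi(\xi)=\sum_{j\in\Z^2}e^{-\pi|q\xi-j|^2/\delta^2}=\delta^2\sum_{y\in\Z^2}e^{-\pi\delta^2|y|^2}e(qy\cdot\xi)
\]
is $\gtrsim1$ on the domain of integration. Using $m\ge0$, then \eqref{eq:m1} and \eqref{eq:divisor}, we bound the integral by a constant times
\[
\int m(\xi_1,\xi_2)\psi(\xi_1)\,d\xi_1\le\delta^2\sum_ye^{-\pi\delta^2|y|^2}\Pr(uv=-qy)\lessapprox\frac{\delta^2}n+\frac1{n^2}.
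\]
Finally, $\delta^2\le1/n$.
\end{proof}

\section{The two steps}\label{sec:two}

Fix $\kappa\in(0,1/8)$, assume $n>n_0(\kappa)$, and set
\[
X=n^{1/4-\kappa}.
\]
Call a function $f\in\ell^2(\Z^2)$ \emph{low} if $\hat f$ vanishes outside $\Maj(X)$, and \emph{high} if $\hat f$ vanishes on $\Maj(X)$. Every $f$ splits orthogonally as $f=f^{\lo}+f^{\hi}$. If $f$ is real, then so are both parts.

\subsection{Initial estimate}
Let $Q$ be the least common multiple of the positive integers up to $X$. For $\gamma_1,\gamma_2$ of order at most $X$, define
\[
\mathfrak S(\gamma_1,\gamma_2)=Q^{-4}\sum_{u,v\in\Z[i]/Q\Z[i]}e(\gamma_1\cdot uv-\gamma_2\cdot\bar uv).
\]
Let $U,V$ be independent complex Gaussians with density $n^{-1}e^{-\pi|z|^2/n}$. For $\eta_1,\eta_2\in\R^2$, define
\[
\mathfrak I(\eta_1,\eta_2)=\E\,e(\eta_1\cdot UV-\eta_2\cdot\bar UV).
\]
On low frequencies the multiplier is the product of these two kernels.

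\begin{lemma}\label{lem:factor}
If $\xi_j=\gamma_j+\eta_j\in\Maj_{\gamma_j}$ for $j=1,2$, then
\[
m(\xi_1,-\xi_2)=\mathfrak S(\gamma_1,\gamma_2)\,\mathfrak I(\eta_1,\eta_2)+O_\kappa(n^{-10}).
\]
\end{lemma}

This is an application of Poisson summation, carried out in \S\ref{sec:poisson}. The next lemma is the reason the argument needs no regularity hypothesis.

\begin{lemma}\label{lem:positive}
For any complex numbers $c_\gamma$, indexed by the $\gamma$ of order at most $X$,
\[
\sum_{\gamma_1,\gamma_2}\mathfrak S(\gamma_1,\gamma_2)\,c_{\gamma_1}\overline{c_{\gamma_2}}\gtrsim\frac{|c_0|^2}{\log n}.
\]
\end{lemma}

\begin{proof}
For each $\gamma$ fix $b(\gamma)\in\Z^2$ with $\gamma=b(\gamma)/Q$, and write $b_j=b(\gamma_j)$. Averaging over $u$ shows that $Q^2\mathfrak S(\gamma_1,\gamma_2)$ is the number of $v$ modulo $Q$ with
\[
(b_1-b_2)\cdot v\equiv0,\qquad (b_1+b_2)\cdot iv\equiv0\pmod Q .
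\]
Let $d_1\mid d_2$ be the Smith invariants of the integer matrix of this system. Thus $d_1$ is the greatest common divisor of the coordinates of $b_1-b_2$ and $b_1+b_2$, and
\[
d_1d_2=|(b_1-b_2)\cdot(b_1+b_2)|=\bigl||b_1|^2-|b_2|^2\bigr| .
\]
The number of solutions is $\gcd(Q,d_1)\gcd(Q,d_2)=\gcd(Q^2,Qd_1,d_1d_2)$. A positive integer is the sum of Euler's function $\varphi$ over its divisors, so
\begin{equation}\label{eq:expand}
\mathfrak S(\gamma_1,\gamma_2)=\sum_{k\mid Q^2}\frac{\varphi(k)}{Q^2}\,1\bigl[k\mid Qd_1\text{ and }k\mid d_1d_2\bigr].
\end{equation}

Put $k'=k/\gcd(k,Q)$. The condition in brackets says that
\[
2b_1\equiv2b_2\equiv0\pmod{k'},\qquad b_1\equiv b_2\pmod{k'},\qquad |b_1|^2\equiv|b_2|^2\pmod k .
\]
This is an equivalence relation on the set of $\gamma$ with $2b(\gamma)\equiv0\pmod{k'}$. The $k$-th term of \eqref{eq:expand} therefore contributes
\[
\frac{\varphi(k)}{Q^2}\sum_{\text{classes }C}\Bigl|\sum_{\gamma\in C}c_\gamma\Bigr|^2\ge0
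\]
to the quadratic form. For $k=Q^2$ we have $k'=Q$, and $\{0\}$ is one of the classes. Its coefficient is
\[
\frac{\varphi(Q^2)}{Q^2}=\prod_{\ell\le X\text{ prime}}\Bigl(1-\frac1\ell\Bigr)\gtrsim\frac1{\log n}
\]
by Mertens' estimate.
\end{proof}

\begin{prop}\label{prop:initial}
Let $A\subset[n]^2$ and $f=1_A$. For every $p\in[n]^2$,
\[
\E\,f^{\lo}(p+uv)\,f^{\lo}(p+\bar uv)\gtrsim\frac{|A|^2}{n^4\log n}.
\]
\end{prop}

\begin{proof}
Let $\phi(\xi)=\hat f(\xi)e(\xi\cdot p)$. Since $f^{\lo}$ is real, the left side equals
\begin{equation}\label{eq:form}
\iint_{\Maj(X)^2}\phi(\xi_1)\overline{\phi(\xi_2)}\,m(\xi_1,-\xi_2)\,d\xi_1d\xi_2 .
\end{equation}

The points $UV$ and $\bar UV$ have the same modulus $\rho=|U||V|$. Given $\rho$, their arguments $\arg V\pm\arg U$ are independent and uniform. Hence
\[
\mathfrak I(\eta_1,\eta_2)=\E\,\sigma_\rho(\eta_1)\overline{\sigma_\rho(\eta_2)},
\]
where $\sigma_\rho(\eta)$ is the average of $e(\eta\cdot y)$ over the circle $|y|=\rho$. Define
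\[
c_\gamma(\rho)=\int_{\gamma+\eta\in\Maj_\gamma}\phi(\gamma+\eta)\,\sigma_\rho(\eta)\,d\eta .
\]
By \eqref{eq:discs}, Lemma~\ref{lem:factor}, and the bound $|\phi|\le|A|$, the expression \eqref{eq:form} is
\[
\E\sum_{\gamma_1,\gamma_2}\mathfrak S(\gamma_1,\gamma_2)\,c_{\gamma_1}(\rho)\overline{c_{\gamma_2}(\rho)}+O_\kappa(n^{-10}|A|^2).
\]
By Lemma~\ref{lem:positive}, it remains to show that $\E|c_0(\rho)|^2\gtrsim|A|^2/n^4$.

Consider the probability density $\omega(y)=n^{-2}e^{-\pi|y|^2/n^2}$ on $\R^2$. The event $n\le|V|^2\le2n$ has probability $\gtrsim1$. For such $V$, the conditional density of $UV$ is at least $\omega/2$. Therefore
\begin{align*}
\E|c_0(\rho)|^2&\gtrsim\int\omega(y)\,\bigl|c_0(|y|)\bigr|^2dy\ge\Bigl|\int\omega(y)\,c_0(|y|)\,dy\Bigr|^2\\
&=\Bigl|\int_{|\eta|\le X/n}\phi(\eta)\,e^{-\pi n^2|\eta|^2}d\eta\Bigr|^2 .
\end{align*}
Extending the last integral to all of $\R^2$ changes it by at most $|A|n^{-2}e^{-\pi X^2}$. The extended integral is
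\[
\sum_{a\in A}\omega(p-a)\ge e^{-2\pi}|A|/n^2 . \qedhere
\]
\end{proof}

\subsection{Inductive step at the apex}
The following is the high-low inequality for points and bisectors.

\begin{prop}\label{prop:apex}
Let $A\subset[n]^2$ with $|A|\ge n^{3/2}$, and let $f=1_A$. If $g$ is high, then
\[
|I(g,f,f)|\lessapprox X^{-1/2}n^{-1}\|g\|_2\,|A| .
\]
\end{prop}

\begin{proof}
For each $v$ define
\[
g_v(x)=\E_s\,g(x-sv),\qquad \nu_v(x)=\E_t\,f(x+itv)f(x-itv).
\]
The substitution $x=p+sv$ gives $I(g,f,f)=\E_v\sum_xg_v(x)\nu_v(x)$. By Cauchy--Schwarz it is enough to prove
\begin{equation}\label{eq:twonorms}
\E_v\|g_v\|_2^2\lessapprox\|g\|_2^2/X,\qquad \E_v\|\nu_v\|_2^2\lessapprox|A|^2/n^2 .
\end{equation}
The first bound follows from Plancherel and Lemma~\ref{lem:pointwise}, because
\[
\E_v\|g_v\|_2^2=\int|\hat g(\xi)|^2\,\E_v\Delta(\xi\cdot v)^2\,d\xi
\]
and $\Delta^2\le\Delta$.

For the second, let $t'$ be an independent copy of $t$. Dropping one of the four factors in $\nu_v^2$ gives
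\begin{equation}\label{eq:triples}
\E_v\|\nu_v\|_2^2\le\E_{v,t,t'}\sum_xf(x+itv)\,f(x-itv)\,f(x+it'v).
\end{equation}
The cases $v=0$, $t=0$, and $t'=\pm t$ have probability $\lesssim1/M$, so they contribute $\lesssim|A|/M$. In all other cases the three points are distinct and collinear. We split according to the number of points of $A$ on their line.

By \eqref{eq:ST}, the lines with at most $|A|^{1/2}$ points carry $\lesssim|A|^2\log n$ triples in total. An ordered triple determines $x$ and the nonzero Gaussian integer $tv$. The divisor bound leaves $\lessapprox1$ choices for $(v,t,t')$, each of probability $\lesssim M^{-4}=n^{-2}$. So these lines contribute $\lessapprox|A|^2/n^2$ to \eqref{eq:triples}.

By \eqref{eq:ST} again, the remaining lines have $\lesssim|A|\log n$ incidences with $A$. Fix such a line and the point $x+itv$ on it. The probability that $iv$ is parallel to the line is $\lesssim1/M$. So these lines contribute $\lessapprox|A|/M$.

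Since $|A|\ge n^{3/2}$, we have $|A|/M\le|A|^2/n^2$. This proves \eqref{eq:twonorms}.
\end{proof}

\subsection{Inductive step at an arbitrary vertex}
Once one of the three functions is low, we can remove high frequencies from either of the others using only $\ell^2$ norms.

\begin{prop}\label{prop:any}
Suppose one of $f_0,f_1,f_2\in\ell^2(\Z^2)$ is low and another is high. Then
\[
|I(f_0,f_1,f_2)|\lessapprox X^{-1/2}n^{-1}\|f_0\|_2\|f_1\|_2\|f_2\|_2 .
\]
\end{prop}

\begin{proof}
Normalize so that $\|f_j\|_2=1$ for each $j$, and write $\xi_0=-\xi_1-\xi_2$. By \eqref{eq:fourier} we must bound the integral of
\[
W=m(\xi_1,\xi_2)\,|\hat f_0(\xi_0)|\,|\hat f_1(\xi_1)|\,|\hat f_2(\xi_2)| .
\]
Any two of $\xi_0,\xi_1,\xi_2$ can serve as the variables of integration.

\medskip\noindent\textbf{Pairs of large height.}
Where $h(\xi_1,\xi_2)>M/3$, Lemma~\ref{lem:pointwise} gives $m\lessapprox1/M$. By \eqref{eq:measure}, the Fourier transform of the low function has $L^1$ norm $\lesssim X^{3/2}/n$. Applying Cauchy--Schwarz to the other two functions, we see that this region contributes
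\[
\lessapprox\frac{X^{3/2}}{Mn}\le\frac{X^{-1/2}}n .
\]

\medskip\noindent\textbf{Fixed denominators.}
Where $h(\xi_1,\xi_2)\le M/3$, we use the notation of \eqref{eq:joint}. Partition this region into pieces $\mathcal R$ according to the triple $(q_0,q_1,q_2)$ and the power of two $H$ with
\[
H\le\max\{1,n|\eta_1|,n|\eta_2|\}<2H .
\]
On such a piece $qH\le h(\xi_1,\xi_2)\le M/3$. Lemma~\ref{lem:pointwise} gives $m\lessapprox1/(qH)$ there, and we also have $\|q\xi_1\|\le2qH/n\le1/M$.

For $k\ge1$, let $a_j(k)$ be the $L^2$ norm of $\hat f_j$ on the set $\{\xi:h(\xi)\le2M/3,\ q(\xi)=k\}$. These sets are disjoint, so $\sum_ka_j(k)^2\le1$. By Cauchy--Schwarz,
\[
\iint_{\mathcal R}W\le\Bigl(\iint_{\mathcal R}m\,|\hat f_2(\xi_2)|^2\Bigr)^{1/2}\Bigl(\iint_{\mathcal R}m\,|\hat f_0(\xi_0)|^2|\hat f_1(\xi_1)|^2\Bigr)^{1/2}.
\]
In the first factor we integrate over $\xi_1$ using Lemma~\ref{lem:integral}. In the second we use the pointwise bound on $m$. The result is
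\begin{equation}\label{eq:piece}
\iint_{\mathcal R}W\lessapprox n^{-1}(qH)^{-1/2}\,a_0(q_0)\,a_1(q_1)\,a_2(q_2).
\end{equation}

\medskip\noindent\textbf{Summing over the denominators.}
Let $f_j$ be the high function, and let $j',j''$ be the other two indices. On $\mathcal R$ we have $h(\xi_j)\le4q_jH$ by Lemma~\ref{lem:unique}. So only pieces with $q_jH\ge X/4$ contribute.

Fix $H$, and sum over the contributing triples $(q_0,q_1,q_2)$. Cauchy--Schwarz gives
\[
\sum\frac{a_0(q_0)a_1(q_1)a_2(q_2)}{(qH)^{1/2}}\le\Bigl(\sum a_{j'}(q_{j'})^2a_{j''}(q_{j''})^2\Bigr)^{1/2}\Bigl(\sum\frac{a_j(q_j)^2}{qH}\Bigr)^{1/2}.
\]
By \eqref{eq:joint}, the pair $(q_{j'},q_{j''})$ determines $q\le M$, and $q_j$ divides $q$. The divisor bound shows that the first sum on the right is $\lessapprox1$.

In the second sum, fix $q_j$. Then $q\le M$ is a multiple of $q_j$, and for each $q$ there are $\lessapprox1$ choices of its divisors $q_{j'},q_{j''}$. Summing $1/q$ over the multiples of $q_j$, we bound the second sum by
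\[
\lessapprox\sum_{q_j\ge X/(4H)}\frac{a_j(q_j)^2}{q_jH}\lesssim\frac1X .
\]
There are $O(\log n)$ values of $H$, so the proposition follows from \eqref{eq:piece}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:incidence}}
We may assume $\eps<1/8$, and we take $\kappa=\eps$ in Section~\ref{sec:two}. Let $f=1_A$ and $g=1_B$. Summing Proposition~\ref{prop:initial} over $p\in B$ gives
\begin{equation}\label{eq:mainterm}
I(g,f^{\lo},f^{\lo})\gtrsim\frac{|A|^2|B|}{n^4\log n}.
\end{equation}
By trilinearity,
\begin{align*}
I(g,f,f)-I(g,f^{\lo},f^{\lo})={}&I(g^{\hi},f,f)+I(g^{\lo},f^{\hi},f)\\
&+I(g^{\lo},f^{\lo},f^{\hi})-I(g^{\hi},f^{\lo},f^{\lo}).
\end{align*}
Proposition~\ref{prop:apex} applies to the first term on the right, and Proposition~\ref{prop:any} applies to the other three. Taking low or high parts does not increase $\ell^2$ norms. Each term is therefore
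\[
\lessapprox X^{-1/2}n^{-1}|A|\,|B|^{1/2}=n^{-9/8+\eps/2}|A|\,|B|^{1/2}
\]
in absolute value. Together with \eqref{eq:mainterm}, this proves the theorem for large $n$. \qed

\subsection{Proof of Theorems~\ref{thm:two} and \ref{thm:main}}
Suppose $|A|^2|B|\ge n^{23/4+\eps}$. Since $|B|\le n^2$, we have $|A|\ge n^{15/8}$. Apply Theorem~\ref{thm:incidence} with $\eps/4$ in place of $\eps$. Its error term is
\[
n^{-9/8+\eps/4}|A|\,|B|^{1/2}\le n^{-4-\eps/4}|A|^2|B|,
\]
so $I(1_B,1_A,1_A)\gtrsim|A|^2|B|/(n^4\log n)$ for large $n$.

The terms of \eqref{eq:defI} in which $s$, $t$, or $v$ vanishes contribute
\[
\lesssim|B|/M\le n^{-17/4}|A|^2|B|,
\]
which is negligible. Every other term comes from an isosceles triangle $(p,a,a')\in B\times A\times A$ with apex $p$. The total weight of one such triple is at most $\Pr(uv=a-p)\lessapprox n^{-2}$, by \eqref{eq:divisor}. For large $n$ there are thus at least $n^{-2-\eps}|A|^2|B|$ triangles. This proves Theorem~\ref{thm:two}.

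Taking $B=A$ shows that a set with no isosceles triangle has $|A|^3<n^{23/4+\eps}$ when $n>n_0(\eps)$. Theorem~\ref{thm:main} follows. \qed

\appendix

\section{Auxiliary proofs}\label{sec:app}

\subsection{Large Bohr sets}
The following is a standard kind of statement from the geometry of numbers.

\begin{lemma}\label{lem:bohr}
Let $R\ge1$, $0<\delta\le1$, and $\theta_1,\theta_2\in\R^2$. Let $K$ be the number of $v\in\Z^2$ with $|v|\le R$ and $\|\theta_j\cdot v\|\le\delta$ for $j=1,2$. Then either $K\lesssim R+R^2\delta$, or there is an integer $q\ge1$ with
\[
q\lesssim R^2/K,\qquad \|q\theta_1\|,\ \|q\theta_2\|\lesssim R\delta/K .
\]
\end{lemma}

\begin{proof}
Consider the lattice in $\R^4$ consisting of the vectors
\[
\Bigl(\frac vR,\ \frac{\theta_1\cdot v-k_1}\delta,\ \frac{\theta_2\cdot v-k_2}\delta\Bigr),\qquad v\in\Z^2,\quad k_1,k_2\in\Z .
\]
Let $S$ be the set of its points in $[-1,1]^4$, so that $|S|\ge K$. If the vectors $v$ occurring in $S$ lie on one line, then $K\lesssim R$. Assume they do not.

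Let $\Gamma$ be the group generated by $S$. Let $d\ge2$ be its rank and $D$ its covolume in its span. The span has a basis drawn from $S$, so each of its points is within $O(1)$ of $\Gamma$. The Voronoi cells of the points of $S$ thus lie in a ball of bounded radius, and $KD\lesssim1$.

Form the $d\times4$ matrix whose rows are a basis of $\Gamma$. By the Cauchy--Binet formula, each $d\times d$ minor is at most $D$ in absolute value. The first two columns are linearly independent, so some nonzero $d\times d$ minor contains them. Subtracting multiples of these two columns from the others shows that this minor is an integer multiple of $R^{-2}\delta^{2-d}$. If $d\ge3$, it follows that $K\lesssim R^2\delta$.

If $d=2$, let $v,v'\in\Z^2$ correspond to the two rows, and put $q=|\det(v,v')|\ge1$. The minor of the first two columns gives $q\le R^2D$. Now pair one of the first two columns with the column belonging to $\theta_j$. The resulting minor has the form $(\pm q\theta-k)/(R\delta)$, where $k\in\Z$ and $\theta$ is a coordinate of $\theta_j$. Both coordinates arise in this way, so $\|q\theta_j\|\lesssim R\delta D$. Since $D\lesssim1/K$, the proof is complete.
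\end{proof}

\subsection{Proof of Lemma~\ref{lem:factor}}\label{sec:poisson}
Let $q_j$ be the order of $\gamma_j$, and put $q=\lcm(q_1,q_2)$ and $T=1+n|\eta_1|+n|\eta_2|$. By \eqref{eq:discs},
\begin{equation}\label{eq:qT}
qT\le q_1q_2\Bigl(1+\frac X{q_1}+\frac X{q_2}\Bigr)\le3X^2=3Mn^{-2\kappa}.
\end{equation}
Regard $z=(u,v)$ as a point of $\Z^4$ or of $\R^4$, and define
\[
\chi(z)=e(\gamma_1\cdot uv-\gamma_2\cdot\bar uv),\qquad
\Psi(z)=e^{-\pi|z|^2}\,e(n\eta_1\cdot uv-n\eta_2\cdot\bar uv).
\]
Then
\[
m(\xi_1,-\xi_2)=(1+O(e^{-n}))\,M^{-4}\sum_{z\in\Z^4}\chi(z)\,\Psi(z/M).
\]
The function $\chi$ is periodic modulo $q$. Write $\chi(z)=\sum_{w\bmod q}\hat\chi(w)e(w\cdot z/q)$, so that $|\hat\chi|\le1$ and $\hat\chi(0)=\mathfrak S(\gamma_1,\gamma_2)$. Poisson summation gives
\[
M^{-4}\sum_{z\in\Z^4}\chi(z)\Psi(z/M)=\sum_{w\in\Z^4}\hat\chi(w)\,\hat\Psi(-Mw/q),
\]
where $\hat\Psi$ is the Fourier transform on $\R^4$. The term $w=0$ equals $\mathfrak S(\gamma_1,\gamma_2)\mathfrak I(\eta_1,\eta_2)$.

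Every derivative of $\Psi$ of order $N$ has $L^1$ norm $\lesssim_NT^N$. Integrating by parts and using \eqref{eq:qT}, for $w\ne0$ we get
\[
|\hat\Psi(-Mw/q)|\lesssim_N\Bigl(\frac{qT}{M|w|}\Bigr)^N\lesssim_N n^{-2\kappa N}|w|^{-N}.
\]
With $N\ge5/\kappa$, these terms sum to $O_\kappa(n^{-10})$. \qed

\end{document}
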